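\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmAp}{Theorem A$'$}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\p}{\mathfrak p}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fg}{\mathfrak g}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
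\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cond}{\mathbf c}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\ch}{\mathrm{ch}}

\begin{document}
\title{Equidistribution of CM points modulo a large prime on the Drinfeld modular curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The rank $2$ Drinfeld $\F_q[T]$-modules in an isogeny class over a finite field $k$ are reductions of CM points, and they occupy about $|k|^{1/2}$ points of the $j$-line. We prove that every individual class of fundamental discriminant is equidistributed, with a power saving, against all trace functions other than some explicit characters. We require $q$ to exceed a fixed power of $[k:\F_q]$ and of the conductor. In this range we deduce the equidistribution of supersingular invariants in short intervals, a Chebotarev theorem inside one isogeny class, and a Lang--Trotter type asymptotic for non-modular families. The proof combines a transversality theorem on hyperelliptic Jacobians with vanishing cycles and Hecke operators.
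\end{abstract}
\maketitle

\section{Introduction}

This article concerns the position of CM points on the special fibre of the Drinfeld modular curve, when the residue field is as large as the discriminant. The CM points then form a very sparse subset of the fibre, and we show that this subset is nevertheless equidistributed. We first describe the problem for elliptic curves.

By Duke's theorem \cite{Duk88}, CM points of discriminant $D$ equidistribute on the complex modular curve as $|D|\to\infty$. Modulo a fixed inert prime, they equidistribute on the finite supersingular locus \cite{Cor02,Vat02,Mic04}. In both cases the test functions are automorphic forms. Now let $D=a^2-4p$ and reduce modulo $p$. One obtains the $j$-invariants of an isogeny class over $\F_p$, a set of about $p^{1/2}$ residues. For $a=0$ these are the supersingular invariants in $\F_p$. Do half of them lie in $[0,p/2]$? Is $j-1$ a square for half of them? Here the test functions are not automorphic, and the whole set is no larger than the error term in Weil's bound. As far as we know, both questions are open, even under the Generalized Riemann Hypothesis.

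The same difficulty appears in the function field version of the Lang--Trotter conjecture studied by Katz \cite{Kat09}. It asks how many fibres of a one-parameter family over a finite field lie in a given isogeny class. Katz treats modular families, for which class number formulas are available. For general families there are results on average (see for instance \cite{Shp13}). Sums over the reductions of singular moduli of a fixed discriminant are studied in \cite{KU23}.

For Drinfeld modules of rank $2$, the automorphic questions have been answered. El-Guindy, Masri, Papanikolas and Zeng \cite{EMPZ} treat supersingular reduction. Alvarado and P\'erez-Pi\~na \cite{AP26}, whose article is our starting point, determine how CM points are shared among the components of the reduction at infinity. Saettone \cite{Sae26} proves Duke's theorem at arbitrary level. We address the non-automorphic questions above.

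Let $q$ be odd, let $A=\F_q[T]$, and let $\p\in A$ be a monic prime with $\deg\p\geq3$. Let $k$ be a finite extension of $\F_\p=A/\p$, and put $d=[k:\F_q]$. Write $\theta\in k$ for the image of $T$ and set $\Theta=\p^{d/\deg\p}$. A Drinfeld module $\phi_T=\theta+g\tau+\Delta\tau^2$ over $k$ has invariant $j(\phi)=g^{q+1}/\Delta$. Its isogeny class is determined by its Frobenius polynomial
\[x^2-ax+\mu\Theta,\qquad a\in A,\quad \deg a\leq d/2,\quad \mu\in\F_q^\times.\]
Let $\cI(a,\mu)$ be the set of $k$-isomorphism classes with this polynomial. We call a non-empty class \emph{fundamental} if $D=a^2-4\mu\Theta$ is square-free of degree $d$, and we write $|D|=q^d=|k|$. By the analogue of Deuring's theory \cite{BK92}, its $j$-invariants are the reductions of the singular moduli with CM by $A[\sqrt D]$.

Fix a prime $\ell\nmid q$ and an isomorphism $\Ql\cong\mathbb C$. Let $\cF$ be a lisse $\Ql$-sheaf on a dense open subset $U$ of $\Gm$ over $k$, pure of weight $0$, and extend it by zero. We denote its trace function by $t_\cF$. Its conductor is
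\[\cond=\operatorname{rank}\cF+\#(\PP^1\smallsetminus U)(\bar k)+\sum_x\operatorname{Swan}_x\cF .\]
We call $\cF$ \emph{admissible} if none of its geometric constituents is a Kummer sheaf of order dividing $q+1$. In particular, the trivial sheaf is not admissible.

\begin{thmA}
There are absolute constants $C,\delta>0$ with the following property. Let $\cF$ be admissible of conductor $\cond$, and suppose that $d\geq C$ and $q\geq(\cond d)^C$. Then every fundamental isogeny class $\cI$ over $k$ satisfies
\[\Big|\frac1{\#\cI}\sum_{\phi\in\cI}t_\cF(j(\phi))\Big|\leq|D|^{-\delta}.\]
\end{thmA}

In the next two statements, $C$ and $\delta$ again denote absolute positive constants. The first is obtained from additive characters.

\begin{thmB}
Suppose that $d\geq C$ and $q\geq d^C$. For every fundamental class $\cI$ and every coset $W$ of an additive subgroup of $k$,
\[\Big|\frac{\#\{\phi\in\cI:j(\phi)\in W\}}{\#\cI}-\frac{\#W}{\#k}\Big|\leq|D|^{-\delta}.\]
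When $k=\F_\p$, the same estimate holds for the set of supersingular invariants in $\F_\p$. In particular, for every prime $\p$ of degree $d$, each interval $\{j_0+h:\deg h<n\}$ with $n>(1-\delta)d$ contains a supersingular invariant modulo $\p$.
\end{thmB}

The second is obtained from coverings of the $j$-line.

\begin{thmC}
Let $X/k$ be a smooth, projective, geometrically connected curve of genus $g_X$, and let $f\colon X\to\PP^1$ be separable of degree $n$. Assume that $f$ is not an $m$-th power in $\bar k(X)$ for any divisor $m>1$ of $q+1$. Suppose that $d\geq C$ and $q\geq((n+g_X)d)^C$. Then, for every fundamental class $\cI$,
\[\sum_{\phi\in\cI}\#\{x\in X(k):f(x)=j(\phi)\}=\big(1+O(|D|^{-\delta})\big)\,\#\cI .\]
If $f$ is Galois with group $G$ and $R\subseteq G$ is a conjugacy class, the proportion of $\phi\in\cI$ whose Frobenius at $j(\phi)$ lies in $R$ is $\#R/\#G+O(|D|^{-\delta})$.
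\end{thmC}

Take for $f$ the $j$-invariant of a family of Drinfeld modules of characteristic $\p$, and let $a\ne0$. The first formula then counts the fibres with Frobenius polynomial $x^2-ax+\mu\Theta$ up to twist. This is the Drinfeld analogue of the count considered by Katz, for families that need not be modular.

\begin{remark}
The constant field may be as small as a power of $\log|D|$, and the exponent $\delta$ does not depend on $d$. We do not reach fixed $q$: the bound on Betti numbers in Lemma \ref{betti} costs a factor $(\cond d)^{O(d)}$. Nor do we treat non-fundamental classes.
\end{remark}

\begin{remark}
Some exclusions are necessary. We have $\mu=(-1)^d/\mathrm N_{k/\F_q}(\Delta)$, so the quadratic character of $j\neq0$ is constant on each class. For $\p=T$ and $a(0)\neq0$, formula \eqref{rec} below gives $\mathrm{Tr}_{k/\F_q}(1/j)=a'(0)/a(0)$. Hence Theorem A is false in characteristic of degree one.
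\end{remark}

\subsection*{Overview of the article}
In Section \ref{S2} we reduce the three theorems to a single estimate, Theorem A$'$. We then use the dictionary between Drinfeld modules and difference operators, due to Drinfeld and Mumford \cite{Dri77,Mum78}. It turns our sum into the trace of Frobenius on the cohomology of a hyperelliptic Jacobian of dimension about $d/2$, with coefficients in a tensor product of $d$ sheaves.

Section \ref{S3} contains the main new ingredient. We show that the singularities of these $d$ sheaves are transverse, in a suitable sense, outside a subset of codimension $\gg d$. This holds for \emph{every} smooth curve in the family. The closest earlier work is that of Shende--Tsimerman \cite{ST17} and Sawin \cite{Saw21} on the mixing conjecture, which involves two translates of theta loci. In our problem the number of translates exceeds the dimension.

In Section \ref{S4} we deduce that the cohomology in the top $\eps d$ degrees is locally constant as the isogeny class varies. This use of vanishing cycles goes back to Katz's appendix to \cite{Hoo91}. In Section \ref{S5} we bound our sums in mean square over large extensions of $\F_q$. For this we average over ideals of small norm, in the spirit of Linnik and of Venkatesh \cite{Ven10}. Local constancy then converts the mean square bound into a bound for each class over $\F_q$.

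\section{Isogeny classes of Drinfeld modules}\label{S2}

\subsection{Drinfeld modules over finite fields}
Our general reference is \cite{Pap23}. Put $\gamma=\lfloor(d-1)/2\rfloor$, the genus of $y^2=D$. A fundamental class is ordinary unless $k=\F_\p$, and its members have endomorphism ring $A[\sqrt D]$. By \cite[Theorem B]{KKP24}, it is a principal homogeneous space under the class group of this ring. Weil's bounds give
\begin{equation}\label{size}
(\sqrt q-1)^{2\gamma}\leq\#\cI\leq2(\sqrt q+1)^{2\gamma}.
\end{equation}
There are $q-1$ isomorphism classes over $k$ with a given $j\neq0$, and fewer than $q^2$ with $j=0$. We shall prove the following statement for every odd $q$.

\begin{thmAp}
There are absolute constants $\eps,C_0>0$ such that, for $d>3/\eps$, $\cF$ admissible and $\cI$ fundamental,
\[\Big|\sum_{\phi\in\cI}t_\cF(j(\phi))\Big|\leq(\cond d)^{C_0d}\,q^{\gamma-\eps d/3}.\]
\end{thmAp}

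Theorem A follows from this and \eqref{size}. For Theorem B, expand the indicator function of $W$ in additive characters. The coefficients have $\ell^1$-norm $1$, and the non-trivial characters give admissible sheaves of conductor $4$. The supersingular modules over $\F_\p$ form the non-empty classes $\cI(0,\mu)$. These are fundamental, and together they contain each non-zero supersingular invariant $q-1$ times.

For Theorem C, apply Theorem A to $f_*\Ql/\Ql$ and, in the Galois case, to its summands attached to the irreducible representations of $G$. They are admissible by the hypothesis on $f$. By Riemann--Hurwitz, their conductors are at most $3n+2g_X$. In both deductions the points outside $U$ account for at most $\cond q^2$ members of $\cI$, which is negligible after adjusting $C$ and $\delta$.

\subsection{The Frobenius polynomial as a morphism}
Put $\theta_i=\theta^{q^i}$, so that $\Theta=\prod_{i\bmod d}(T-\theta_i)$. A point of $\operatorname{Res}_{k/\F_q}(\Aff^1\times\Gm)$ over an algebraically closed field $\kappa\supseteq k$ is a $d$-periodic sequence $(g_i,\Delta_i)_{i\in\Z}$. Attach to it the $\kappa(T)$-plane $V$ spanned by vectors $e_i$ subject to
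\begin{equation}\label{rec}
(T-\theta_i)e_i=g_ie_{i+1}+\Delta_ie_{i+2}\qquad(i\in\Z).
\end{equation}
The operator $\pi\colon e_i\mapsto e_{i+d}$ has trace $a\in\kappa[T]$ of degree at most $d/2$. Its determinant is $\mu\Theta$, where $\mu=(-1)^d/\prod\Delta_i$. For a Drinfeld module we have $(g_i,\Delta_i)=(g^{q^i},\Delta^{q^i})$. Then \eqref{rec} describes its motive, with $e_i=\tau^i$, and $x^2-ax+\mu\Theta$ is its Frobenius polynomial.

Let $\cA$ be the variety of pairs $(a,\mu)$ with $\mu\neq0$ for which $D$ is square-free of degree $d$. It is open in an affine space of dimension $d+1-\gamma$. Let $\cM$ be its inverse image in the Weil restriction. We obtain a morphism $\ch\colon\cM\to\cA$ over $\F_q$. Set
\[j_i=g_ig_{i+1}/\Delta_i,\qquad \cP=\bigotimes_{i\bmod d}j_i^*\cF_i,\]
where the $\cF_i$ are the Galois conjugates of $\cF$. The sheaf $\cP$ is pulled back from the tensor induction of $\cF$, so it is defined over $\F_q$.

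Let $Q=q^n$ with $n\equiv1\pmod d$, and let $k_Q=k\otimes\F_Q=\F_{Q^d}$. The $\F_Q$-points of $\cM$ are Drinfeld $\F_Q[T]$-modules over $k_Q$. For $(a,\mu)\in\cA(\F_Q)$, let $S_Q(a,\mu)$ be the sum of the trace function of $\cF$ over the corresponding isogeny class, which may be empty. Each member of this class has automorphism group $\F_Q^\times$. The trace formula therefore gives
\begin{equation}\label{trace}
\tr\big(\mathrm{Frob}_Q\mid(R\ch_!\cP)_{(a,\mu)}\big)=\frac{Q^d-1}{Q-1}\,S_Q(a,\mu).
\end{equation}

\subsection{Spectral curves and their Jacobians}\label{Sjac}
Fix $(a,\mu)\in\cA(\kappa)$. Let $\rho\colon\cC\to\PP^1$ be the smooth projective double cover $\pi^2-a\pi+\mu\Theta=0$, and put $y=2\pi-a$. Let $P_i$ be the point $(T,\pi)=(\theta_i,0)$. Label the points at infinity so that $\infty_i+\infty_{i+1}=\rho^*\infty$ for all $i$. These labellings form an \'etale cover $\tilde\cA\to\cA$ of degree $1$ or $2$. The divisor of $\pi$ is $\sum_{i\bmod d}(P_i-\infty_i)$, and $\rho$ maps the subscheme $\sum_{i\bmod d} P_i$ isomorphically onto $\{\Theta=0\}$.

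For $L\in J=\operatorname{Pic}^{\gamma-1}(\cC)$, define
\[L_0=L,\qquad L_{i+1}=L_i(\infty_i-P_i),\qquad E_i=\rho_*L_i .\]
The $E_i$ are bundles of degree $-2$ with a common generic fibre $V$, and $E_{i+d}=\pi E_i$. We refer to the integers $i$ as \emph{sites}. A site is \emph{regular} if $H^0(E_i)=0$, that is, if $E_i\cong\cO(-1)^2$.

At a regular site, $H^0(L_i(\infty_i))$ is a line. Choose a generator $e_i$. If $i$ and $i+1$ are regular, then $e_i,e_{i+1}$ is a basis of $H^0(E_i(\infty))$, because the two lines meet inside $H^0(L_{i+1})=0$. Also $(T-\theta_i)e_i\in H^0(E_{i+1}(\infty))$. Hence three consecutive regular sites give an equation \eqref{rec}. We have $\Delta_i\neq0$, since otherwise $e_i\in H^0(L_i)$. The quantity $j_i$ does not depend on the generators. It is thus a function on the open subset of $J$ where $i,\dots,i+3$ are regular.

Conversely, given a point of $\cM$, put $E_i=\cO(-\infty)e_i\oplus\cO(-\infty)e_{i+1}$. By \eqref{rec}, away from $\infty$ we have $E_{i+1}\subset E_i$, with quotient of length one at $\theta_i$. At $\infty$ we have $E_i\subset E_{i+1}\subset E_{i+2}=TE_i$. So $\pi$ preserves $E_i$ away from $\infty$, and $T^{-\gamma-1}\pi$ preserves it at $\infty$. It follows that $E_i=\rho_*L_i$ for a chain as above. For even $d$, the point $\infty_i$ is the one where $T^{d/2}/\pi=\Delta_i\Delta_{i+2}\cdots\Delta_{i+d-2}$.

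Work over $\bar k$. Let $\cJ\to\tilde\cA$ be the family of the varieties $J$, and let $\cJ^\circ$ be the open subset where all sites are regular. The choices of $e_0,\dots,e_{d-1}$, up to a common scalar, form a $\Gm^{d-1}$-torsor $\varpi\colon\mathcal T\to\cJ^\circ$. The two constructions above are mutually inverse, so $\mathcal T\to\cM$ is bijective on geometric points. Both varieties are smooth and irreducible. By Zariski's main theorem the map is a universal homeomorphism, and we may identify their \'etale sheaves.

Let $\cG_i$ be the extension by zero of $j_i^*\cF_i$ to $\cJ$, and put $\cG=\bigotimes_{i\bmod d}\cG_i$. Then $\cG$ vanishes outside $\cJ^\circ$, and $\cP=\varpi^*\cG$.

\section{Transversality on the Jacobian}\label{S3}

In this section $\eps$ is a sufficiently small absolute constant and $d>3/\eps$. Implied constants are absolute and do not depend on $\eps$. Fix a curve $\cC/\kappa$ as above and a point $L\in J(\Omega)$, where $\Omega\supseteq\kappa$ is a large algebraically closed field. We assume throughout that
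\begin{equation}\label{generic}
\operatorname{trdeg}_\kappa\kappa(L)\geq\gamma-\eps d .
\end{equation}
In other words, $L$ lies over a point of codimension at most $\eps d$.

For an interval of sites $K=[b,c]$ of length $c-b\le d$, put $Z_K=\sum_{b\leq i<c}[\theta_i]$. Let $\cB_K$ be the smooth stack classifying a rank $2$ bundle $E$ of degree $-2$ on $\PP^1$, a line in its fibre at $\infty$, and an invertible quotient of $E|_{Z_K}$. These data amount to a chain $E_b,\dots,E_c$. A Poincar\'e bundle therefore gives a morphism $J\to\cB_K$. The definition of $j_i$ used only the chain, so $j_i$ comes from an open substack of $\cB_K$ whenever $[i,i+3]\subseteq K$.

\begin{theorem}\label{trans}
There is an absolute constant $\alpha>0$, independent of $\eps$, with the following property. Let $K_1,\dots,K_n$ be intervals of positive length with regular endpoints, pairwise disjoint modulo $d$, and with $\sum\#K_\nu\leq\alpha d$. Then $J\to\prod_\nu\cB_{K_\nu}$ is smooth at $L$.
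\end{theorem}

Let $\fg=\mathfrak{sl}(V)$, with the form $\langle X,Y\rangle=\tr(XY)$. Let $\ad E_i\subset\fg$ be the self-dual bundle of traceless endomorphisms of $E_i$. For $b<c$, the tangent space of $\cB_K$ is $H^1(\bigcap_{i\in K}\ad E_i)$. By Serre duality, its cotangent space is
\begin{equation}\label{cot}
H^0\Big(\PP^1,\big(\textstyle\sum_{i\in K}\ad E_i\big)(-2\infty)\Big).
\end{equation}
The codifferential of $J\to\cB_K$ sends $N$ to $\langle N,y\rangle\,dT/y$, up to a constant.

At a finite place, $E_b/E_c$ is cyclic. Hence there is a local basis $u,v$ and a uniformizer $t$ with $E_m=\langle u,t^{n_m}v\rangle$, where $n_m$ is non-decreasing. For $b\leq i\leq i'\leq c$, it follows that
\begin{equation}\label{apt}
\Big(\sum_{b\leq m\leq i}\ad E_m\Big)\cap\Big(\sum_{i'\leq m\leq c}\ad E_m\Big)=\bigcap_{i\leq m\leq i'}\ad E_m\qquad\text{away from }\infty .
\end{equation}
At $\infty$ there are only two homothety classes of lattices, and they are adjacent. So we also have
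\begin{equation}\label{move}
\ad E_m\subseteq(\ad E_i)(Z_K+\infty)\qquad(i,m\in K).
\end{equation}

A \emph{frame} at a regular site $i$ is a basis of $H^0(E_i(\infty))$. We fix frames compatible with $\pi$. Each of them identifies $\ad E_i$ with $\mathfrak{sl}_2\otimes\cO$.

\subsection{The case of one interval}

\begin{lemma}\label{short}
Let $Z$ be an effective divisor on $\PP^1_\Omega$ with $c-b+2\deg Z\leq(\frac12-2\eps)d$. If $N$ is a global section of $(\sum_{i=b}^c\ad E_i)(Z)$ and $\langle N,y\rangle=0$, then $N=0$. In particular, $J\to\cB_{[b,c]}$ is smooth at $L$ when $0<c-b\leq d/4$.
\end{lemma}

\begin{proof}
Since $Ny+yN=\langle N,y\rangle=0$, the operator $N$ is semilinear for the hyperelliptic involution $\iota$. If $N\neq0$, it gives a non-zero map
\[\iota^*\big(L_b(-P_b-\dots-P_{c-1})\big)\longrightarrow L_b\big(\rho^*(Z+\infty)\big).\]
Now $L\otimes\iota^*L$ and $\cO(\rho^*Z)$ are powers of $\rho^*\cO(1)$. So $L^{\otimes2}$, twisted by a bundle defined over $\kappa$, is effective of degree $c-b+2\deg Z+2$. Multiplication by $2$ is finite, so this number bounds $\operatorname{trdeg}_\kappa\kappa(L)$. That contradicts \eqref{generic}.
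\end{proof}

A \emph{window} is an interval $[i,i+l]$ with $i$ regular and $l\leq d/8$. It is \emph{bad} if some non-zero $N\in\fg$ preserves $E_{i+l}$ away from $\infty$ and is, in the frame at $i$, a polynomial matrix of degree $m$ with $16(m+1)\leq l$.

\begin{lemma}\label{few}
\textup{(1)} There are $O(\eps d)$ sites $i$ modulo $d$ at which $j_i(L)$ is undefined or lies in $\kappa$.

\textup{(2)} Bad windows with disjoint interiors modulo $d$ have total length $O(\eps d)$.
\end{lemma}

\begin{proof}
It suffices to count inside one interval $K=[b,c]$ of length $\lfloor d/4\rfloor$, and then to use $O(1)$ overlapping such intervals. Pull back along a smooth atlas $B\to\cB_{[b,b]}$, and lift $L$ generically. By Lemma \ref{short}, we get a point of codimension at most $\eps d$ in $B\times_{\cB_{[b,b]}}\cB_K$.

This scheme is a tower over $B$. Its step $i$ chooses the modification at $\theta_i$ from an open subset of a projective line. Let $\kappa_i$ be the algebraic closure of the field generated by the point of $B$ and the steps before $i$. Call step $i$ \emph{special} if $\kappa_{i+1}=\kappa_i$. There are at most $\eps d$ special steps. Put $h_i=h^0(E_i)$. The condition $h_b=h>0$ has codimension $2h-1$ in $B$, so $h_b\leq\eps d$ and $h_{b+1}\leq\eps d+1$.

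(1) We have $h^0(E_i(\infty))=\max(h_i+1,2)$, and $E_{i+2}$ is obtained from $E_i(\infty)$ by steps $i$ and $i+1$. A generic modification of a bundle on $\PP^1$ lowers $h^0$ by one, if it is positive. So if $s_i$ of these two steps are special, then
\[h_{i+2}\leq\max(h_i-1,0)+s_i .\]
Summing over $i$ shows that there are $O(\eps d)$ irregular sites.

Suppose now that $i,\dots,i+3$ are regular and that steps $i+1$ and $i+2$ are not special. Choose each $e_m$ over $\kappa_m$. By \eqref{rec}, $g_m$ is a coordinate for step $m+1$. Hence $g_i,\Delta_i\in\kappa_{i+2}^\times$ and $g_{i+1}\notin\kappa_{i+2}$. So $j_i\notin\kappa$.

(2) The steps in a window define a point of $\PP^1(\cO_Z)$, where $Z=Z_{[i,i+l]}$. Fix $N\neq0$ of degree $m$. Consider a point of multiplicity $z$ in $Z$, at which $N$ vanishes to order $v\leq z$. A line preserved by $N$ is a zero modulo $t^{z-v}$ of a primitive binary quadratic form. Factoring the form over an extension, we see that its zeros lie in at most two classes modulo $t^{\lceil(z-v)/2\rceil}$. So these lines form a set of dimension at most $(z+v)/2$. This bound is trivial when $v>z$.

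Sum over the points of $Z$ and let $N$ vary. The steps of a bad window then have transcendence degree at most $(l+m)/2+3(m+1)\leq3l/4$ over $\kappa_i$. At least a quarter of them are therefore special.
\end{proof}

\subsection{Relations}
Let $I\subset\Z$ be a non-empty $d$-periodic set of regular sites. Let $\fg^I$ be the Lie algebra of families $(X_i)_{i\in I}$ in $\fg$ with $X_{i+d}=\pi X_i\pi^{-1}$. It carries the form $\langle X,Y\rangle=\sum_{i\bmod d}\langle X_i,Y_i\rangle$. Let $M\in\fg^I$ be the constant family $y$. In the frames, it is a tuple of polynomial matrices $M_i(T)$.

A \emph{relation} is an element $N\in\fg^I$ with $\langle N,M\rangle=0$. We use the following terms.
\begin{itemize}
\item The \emph{size} of $N$ is $\sum_{i\bmod d}(1+\deg Z_i)$, where $Z_i$ is the polar divisor of $N_i$ as a rational section of $\ad E_i$.
\item $N$ has \emph{degree at most $m$} if $Z_i\leq m\infty$ for all $i$.
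\item $N$ is \emph{supported} in an interval $K$ of length less than $d$ if it vanishes outside $K+d\Z$. It is then \emph{trivial} if $\sum_{i\in I\cap K}N_i=0$.
\item $N$ is \emph{reduced} if $\sum_{i\in I\cap K}N_i\neq0$ for every interval $K$ of length at most $d/4$ that meets $I$.
\end{itemize}
We may \emph{merge} the terms in an interval of length $l$, replacing them by their sum at one of their sites. If $Z$ bounds all their polar divisors, then by \eqref{move} the new term contributes at most $\deg Z+l+2$ to the size.

Through the frames, a subspace $\cS\subseteq\fg^I$ defines a subbundle $\bigoplus\cO(-m_\nu)$ of a trivial bundle. It thus has a basis of polynomial vectors of degrees $m_\nu$, which we call \emph{minimal}. Its \emph{height} is $\hgt\cS=\sum m_\nu$. Additivity of degrees gives
\[\hgt\cS^\perp=\hgt\cS,\qquad\hgt(\cS\cap\cS')+\hgt(\cS+\cS')\leq\hgt\cS+\hgt\cS'.\]
Moreover, if a subsheaf $\mathcal K$ of a trivial bundle maps to another trivial bundle, its image spans a space of height at most $-\deg\mathcal K$.

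The next lemma says that one small relation forces many others.

\begin{lemma}\label{coiso}
Let $N$ be a relation of size at most $s$, where $s\geq\eps d$. There is a space of relations $\cN\subseteq\fg^I$ of height at most $21s$ such that
\[\langle N,[X,Y]\rangle=0\qquad\text{for all }X,Y\in\cN^\perp .\]
\end{lemma}

\begin{proof}
Let $\tilde J$ be the bundle of frames at the sites of $I$, over the open subset of $J$ where they are regular. It is smooth of dimension at most $\gamma+4s$. Regard the matrices $N_i(T)$ as fixed. They are defined over a field of transcendence degree at most $4s$ over $\kappa$. By \eqref{generic}, the subscheme of $\tilde J$ defined by $\sum\tr(N_iM_i)=0$ has dimension at least $\gamma-\eps d-4s$ at our point. So the differential of $\sum\tr(N_iM_i)$, which takes values in $\Omega(T)$, has rank $w\leq9s$ over $\Omega$.

We evaluate it on the classical Lax vector fields \cite{Mum84}. For $z\in\Omega$, deform $L$ by multiplying its lattice above $z$ by $1+\epsilon y/(T-z)$, where $\epsilon^2=0$. The columns of $1+\epsilon M_i(z)/(T-z)$ form a frame of the deformed bundle $E_i$. Hence each $M_i$ varies by $[M_i(z),M_i(T)]/(z-T)$. Putting $v=[M,N]$, we conclude that
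\[\langle M(z),v(T)\rangle=(z-T)\,f(z)\cdot u(T)\]
for some $f\in\Omega[z]^w$ and $u\in\Omega(T)^w$.

Let $\Lambda$ be the $\Omega$-span of the vectors $(M(z),zf(z),f(z))$ for $z\in\Omega$. It is orthogonal to $(v,-u,Tu)$. Define
\[\cS=\{X\in\fg^I:(X,T\xi,\xi)\in\Lambda\otimes\Omega(T)\text{ for some }\xi\in\Omega(T)^w\}.\]
Then $M\in\cS$ and $v\perp\cS$. The kernel of the map $\Lambda\otimes\cO\to\cO(1)^w$, $(X,\xi',\xi)\mapsto\xi'-T\xi$, has degree at least $-w$. Hence $\hgt\cS\leq w$.

Clearing the poles of $N$ shows that $\hgt[N,\cS]\leq w+3s$. So $\cN=\cS^\perp+[N,\cS]$ has height at most $21s$. It is orthogonal to $M$, because $\langle M,[N,X]\rangle=\langle v,X\rangle$. Finally, if $X,Y\in\cN^\perp$, then $X\in\cS$ and so $Y\perp[N,X]$.
\end{proof}

\subsection{The case of two sites}

\begin{lemma}\label{two}
There is an absolute $\eta_0>0$ with the following property. If $I=\{i,i+l\}+d\Z$ with $0.4d\leq l\leq0.6d$, then $I$ carries no non-zero relation of size at most $\eta_0d$.
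\end{lemma}

\begin{proof}
Start with the line spanned by such a relation. Apply Lemma \ref{coiso} to each vector of a minimal basis, add the resulting spaces to it, and repeat. Since $\dim\fg^I=6$, this stabilizes after at most six rounds. We obtain a space of relations $\cN\neq0$ of height $O(\eta_0d)$ such that $\cS=\cN^\perp$ is a Lie subalgebra of $\fg\oplus\fg$.

For small $\eta_0$, Lemma \ref{short} shows that $\cN$ meets each factor trivially. So the proper subalgebra $\cS$ surjects onto both factors. As $\fg$ is simple, Goursat's lemma shows that $\cS$ is the graph of conjugation by some $u\in\mathrm{GL}(V)$. It contains $(y,y)$, so $u$ lies in the function field of $\cC$.

Scale $u$ so that its matrix, from the frame at $i$ to the frame at $i+l$, is a primitive polynomial matrix of degree $n$. The Pl\"ucker coordinates of the graph include $1$ and the entries of $\operatorname{Ad}u$, so $2n\leq\hgt\cS=O(\eta_0d)$. We have $uL_i\subseteq L_{i+l}(n\rho^*\infty)$. Thus $u$ vanishes on $P_i+\dots+P_{i+l-1}$, and its poles are bounded by $(n+\lceil l/2\rceil)\rho^*\infty$. For small $\eta_0$ we have $n+\lceil l/2\rceil<\min(\gamma+1,l)$. Hence $u$ is a polynomial in $T$ of degree less than $l$. But it is divisible by $\prod_{m=i}^{i+l-1}(T-\theta_m)$, a contradiction.
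\end{proof}

\subsection{The case of many sites}
Fix $\eta=\min(\eta_0/8,1/50)$. From now on, intervals may have real endpoints. A \emph{gap} is an interval $[i,i']$ between consecutive elements of $I$. Given $i_0\in I$ and a positive integer $m_0\leq d/8$, define the following sums over gaps:
\[\sigma_+=\sum_{i_0\leq i\leq i_0+\eta d}\min(i'-i,m_0),\qquad\sigma_-=\sum_{i_0-\eta d\leq i'\leq i_0}\min(i'-i,m_0).\]
Both are at least $\min(m_0,\eta d)$.

\begin{lemma}\label{count}
Let $N$ be a reduced relation on $I$ of size at most $s$, where $s\geq\eps d$. Let $K_+$ and $K_-$ be intervals of length less than $d$ that both contain $[i_0-\eta d,i_0+\eta d]$ and that together cover $I$ modulo $d$. Suppose that every relation on $I$ of degree at most $m_0$ supported in $K_+$ or in $K_-$ is trivial. Then $\min(\sigma_+,\sigma_-)\ll s$.
\end{lemma}

\begin{proof}
Attach to a gap $[i,i']$ the window $[i,i+l]$ with $l=\min(i'-i,\lfloor d/8\rfloor)$. For $0\leq m\leq m_0$, call the gap an \emph{$m$-cut} if its window is not bad and $l\geq16(m+2)$.

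Consider a trivial relation of degree at most $m$ supported in $K_\pm$. Let $\Sigma$ be the sum of its terms in $K_\pm$ to the left of an $m$-cut $[i,i']$. Then $-\Sigma$ is the sum of its terms to the right. By \eqref{apt} and \eqref{move}, $\Sigma$ is a polynomial matrix of degree at most $m+1$ in the frame at $i$, and it preserves $E_{i+l}$ away from $\infty$. The window is not bad, so $\Sigma=0$.

Let $r_\pm(m)$ be the number of $m$-cuts among the gaps in $\sigma_\pm$, and suppose that both numbers are positive. Between these cuts lie $r=r_+(m)+r_-(m)-1$ blocks of sites, all inside $[i_0-\eta d,i_0+\eta d]$. Let $\mathcal X\cong\fg^r$ be the space of families that are constant on each block and zero at all other sites modulo $d$. Since $N$ is reduced, its sum over each block is non-zero. So the form $\langle N,[X,Y]\rangle$ has rank $2r$ on $\mathcal X$.

Take $\cN$ from Lemma \ref{coiso}, and let $\cN_\pm$ be its subspace of elements supported in $K_\pm$. Then $\hgt\cN_\pm\leq21s$. Let $n_\pm(m)$ be the number of vectors of degree greater than $m$ in a minimal basis of $\cN_\pm$. The other basis vectors have sum zero on each block, as we saw above. Hence $\mathcal X_\pm=\mathcal X\cap\cN_\pm^\perp$ has codimension at most $n_\pm(m)$ in $\mathcal X$.

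Any $X\in\mathcal X_+$ agrees on $K_+$ with some $\tilde X\in\cN^\perp$, and any $Y\in\mathcal X_-$ agrees on $K_-$ with some $\tilde Y\in\cN^\perp$. At each site outside the blocks, one of $\tilde X,\tilde Y$ vanishes. Therefore
\[\langle N,[X,Y]\rangle=\langle N,[\tilde X,\tilde Y]\rangle=0 .\]
It follows that $2\max(r_+(m),r_-(m))\leq2r\leq n_+(m)+n_-(m)$.

The functions $r_\pm$ are non-increasing, and $\sum_mn_\pm(m)=\hgt\cN_\pm$. Sum the last inequality over $m\le m_0$, stopping if one of $r_\pm$ vanishes. For at least one sign, we get $\sum_{m\leq m_0}r_\pm(m)\leq21s$. On the other hand, a gap whose window is not bad is an $m$-cut for at least $\min(i'-i,m_0)/16-2$ values of $m$. There are at most $s$ gaps in $\sigma_\pm$. By Lemma \ref{few}(2), those with bad windows contribute $O(\eps d)$. So $\sigma_\pm\ll s$ for that sign.
\end{proof}

\begin{proposition}\label{norel}
There are absolute constants $0<\alpha<\beta\leq\eta$ such that:
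\begin{enumerate}
\item every relation of size at most $\beta d$ supported in an interval of length $(\frac12+\eta)d$ is trivial;
\item no relation of size at most $\alpha d$ is reduced.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $N$ be a non-trivial such relation, supported in $[b,c]$. Delete runs of consecutive terms with sum zero until none remains. We may thus assume that $N$ is reduced and that $I\subset[b,c]+d\Z$.

Suppose that some $i_0\in I$ lies in $[b+3\eta d,c-3\eta d]$. The intervals $K_-=[b,i_0+\eta d]$ and $K_+=[i_0-\eta d,c]$ have length at most $(\frac12-\eta)d$. By Lemma \ref{short}, the hypothesis of Lemma \ref{count} holds with $m_0=\lfloor\eta d/4\rfloor$. Hence $m_0\ll\beta d$, which is false for small $\beta$.

So all sites in $[b,c]$ lie within $3\eta d$ of an endpoint. Merging gives a non-zero relation of size at most $8\eta d$ on one or two sites. This contradicts Lemma \ref{short} or Lemma \ref{two}.

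(2) Let $N$ be reduced of size at most $\alpha d$. Put $\beta'=\beta/14$ and assume $\alpha\leq\beta'$. Let $\sigma(m)=\sum\min(i'-i,m)$, the sum running over all gaps modulo $d$. Let $m_0$ be least with $\sigma(m_0)\geq\beta'd$. There are at most $\alpha d$ gaps, so $m_0\leq\sigma(m_0)\leq2\beta'd$.

Take any relation on $I$ of degree at most $m_0$, supported in an interval of length $(\frac12+\eta)d$. Within this interval, merge the runs of sites joined by gaps shorter than $m_0$. The result has size at most
\[(m_0+2)\big(1+\sigma(m_0)/m_0\big)+\sigma(m_0)\leq7\sigma(m_0)\leq\beta d .\]
So the relation is trivial by (1). Lemma \ref{count} therefore applies to every $i_0\in I$, with $K_-=[i_0-d/2,i_0+\eta d]$ and $K_+=[i_0-\eta d,i_0+d/2]$.

We claim that $\sigma_+$ and $\sigma_-$ are both at least $\lambda=\eta\beta'd/8$ for some $i_0$. If $m_0\geq\lambda$, any $i_0$ will do. Otherwise, choose an interval of length $\eta d$ such that the gaps starting in it contribute at least $4\lambda$ to $\sigma(m_0)$. Each contributes less than $\lambda$, so some site $i_0$ divides them into two groups that each contribute at least $\lambda$. This proves the claim. We get $\lambda\ll\alpha d$, which is false for small $\alpha$.
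\end{proof}

\begin{proof}[Proof of Theorem \ref{trans}]
If the map is not smooth at $L$, there are cotangent vectors $N_\nu$ as in \eqref{cot}, not all zero, with $\sum\langle N_\nu,y\rangle=0$. Discard those that vanish, and place each remaining $N_\nu$ at the left endpoint of $K_\nu$. By \eqref{move}, this is a relation of size at most $\alpha d$. By Proposition \ref{norel} it is not reduced. So some consecutive terms $N_\nu,\dots,N_{\nu'}$, whose sites span at most $d/4$, have sum zero.

Let $i$ be the right endpoint of $K_\nu$. By \eqref{apt} with $i'=i$, the term $N_\nu$ lies in $\ad E_i$ away from $\infty$. By \eqref{cot} and \eqref{move}, it is then a section of $(\ad E_i)(-\infty)\cong\cO(-1)^3$. So $N_\nu=0$, a contradiction.
\end{proof}

\section{The cohomology of an isogeny class}\label{S4}

\subsection{Local constancy in high degrees}
Put $w_0=2(\gamma+d-1)-\eps d+1$. The fibres of $\ch$ have dimension $\gamma+d-1$.

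\begin{theorem}\label{lisse}
The sheaf $R^i\ch_!\cP$ is lisse on $\cA$ for every $i\geq w_0$.
\end{theorem}

\begin{proof}
We may work over $\bar k$ and on $\tilde\cA$. Let $L$ be a point of a geometric fibre $J$ that satisfies \eqref{generic}. Let $K_1,\dots,K_n$ be the components, modulo $d$, of the union of the intervals $[i-1,i+4]$, where $i$ runs over the sites in Lemma \ref{few}(1). Their total length is $O(\eps d)$. Their endpoints are regular, since every irregular site is interior to one of them. For small $\eps$, Theorem \ref{trans} and the fibrewise criterion show that
\[\cJ\longrightarrow\tilde\cA\times\prod_\nu\cB_{K_\nu}\]
is smooth at $L$. Near $L$, each factor $\cG_i$ is either lisse or pulled back from some $\cB_{K_\nu}$. Every constructible sheaf is universally locally acyclic over a field \cite[Th.\ finitude, 2.16]{Del77}. Hence $\cG$ is universally locally acyclic over $\tilde\cA$ near $L$.

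Now pull back to a strictly henselian trait over $\tilde\cA$, with special fibre $J$. By what we have shown, the vanishing cycles $R\Phi\cG$ have support of dimension less than $\gamma-\eps d$. The support of $R^m\Phi\cG$ also has dimension at most $\gamma-m$, because nearby cycles are right $t$-exact \cite[4.4.2]{BBD82}. Together these bounds give
\[H^i(J,R\Phi\cG)=0\qquad\text{for }i\geq2\gamma-\eps d .\]

The complex $R\ch_!\cP$ is computed by the extension by zero of $R\varpi_!\cP$ to the proper family $\cJ$. The cohomology sheaves of this extension are direct sums of copies of $\cG$, in degrees at most $2(d-1)$. So its vanishing cycles have no cohomology on $J$ in degrees $\geq w_0-1$. All specialization maps are therefore isomorphisms in degrees $i\geq w_0$.
\end{proof}

\subsection{Betti numbers}

\begin{lemma}\label{betti}
For every fibre $Y$ of $\ch$ over $\bar k$, we have $\sum_i\dim H^i_c(Y,\cP)\leq(\cond d)^{O(d)}$.
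\end{lemma}

\begin{proof}
For a sheaf $\mathcal E$ on $\Aff^n$, write $b(\Lambda,\mathcal E)$ for the sum of its compactly supported Betti numbers on a subvariety $\Lambda$. Its \emph{complexity} $c(\mathcal E)$ is the maximum of $b(\Lambda,\mathcal E)$ over generic affine subspaces of all dimensions. By \cite[\S8]{SFFK23},
\begin{equation}\label{qst}
b(\Aff^n,\mathcal E\otimes\mathcal E')\ll13^n(n+2)!\,c(\mathcal E)\,c(\mathcal E').
\end{equation}

Choose a point $s_i$ at which $\cF_i$ is lisse. Divide $Y$ into $2^d$ strata according to the set of $i$ with $j_i=s_i$. On a stratum, use the coordinates $g_i$, $\Delta_i^{\pm1}$ and, for the remaining $i$, $v_i=1/(j_i-s_i)$. The stratum is then closed in $\Aff^n$ with $n\leq4d$, and is cut out by $O(d)$ equations of degree $O(d)$. By \cite{Kat01}, $r$ equations of degree at most $m$ in $\Aff^n$ give a Betti sum of at most $6\cdot2^r(rm+3)^{n+1}$. So the constant sheaf on the stratum has complexity $d^{O(d)}$.

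Up to a constant factor of rank at most $\cond^d$, the sheaf $\cP$ on the stratum is the restriction of $\mathcal E=\bigotimes v_i^*\mathcal E_i$. Here $\mathcal E_i$ is $\cF_i$ written in the coordinate $v_i$, so it is lisse at $v_i=\infty$. By \eqref{qst}, it remains to bound $c(\mathcal E)$.

Let $\mathcal K$ be a sheaf on an affine subspace $\Lambda$. The singular points of a generic translate $\mathcal E_i'$ of $\mathcal E_i$ avoid those of $Rv_{i!}\mathcal K$. The Grothendieck--Ogg--Shafarevich formula gives
\[\chi_c(\Lambda,\mathcal K\otimes v_i^*\mathcal E_i')=r\,\chi_c(\Lambda,\mathcal K)-\sum_x(r+\operatorname{Swan}_x)\,\chi_c(\Lambda',\mathcal K).\]
Here $r$ is the rank of $\cF$, the point $x$ runs over its singularities, and $\Lambda'$ is the generic fibre of $v_i$ on $\Lambda$. The absolute values of the coefficients add up to at most $\cond^2$. By induction, $|\chi_c(\Lambda,\mathcal E)|\leq\cond^{2d}$ for generic $\Lambda$.

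On $\Lambda$, the sheaf $\mathcal E$ is the extension by zero of a lisse sheaf on a smooth affine open subset. So $H^i_c$ vanishes for $i<\dim\Lambda$. For $i>\dim\Lambda$, it is a quotient of $H^{i-2}_c$ of a generic hyperplane section $\Lambda\cap H$, by Deligne's weak Lefschetz theorem \cite[3.4.1]{Kat93}. Hence $b(\Lambda,\mathcal E)\leq\cond^{2d}+2b(\Lambda\cap H,\mathcal E)$, and $c(\mathcal E)\leq2^{n+1}\cond^{2d}$.
\end{proof}

\section{From the mean square to every class}\label{S5}

Fix $q$, $k$ and an admissible sheaf $\cF$ of rank $r$. Choose a multiple $n_1$ of $d$ such that $q^{n_1}\equiv1$ modulo the order of each finite-order Kummer constituent of $\cF$. In this section $Q=q^n$ with $n\equiv1\pmod{n_1}$, and implied constants may depend on everything except $Q$. No geometric constituent of $\cF$ is a Kummer sheaf of order dividing $Q+1$. Put $e=\lfloor d/6\rfloor$.

\subsection{Hecke operators}
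Let $\fl$ and $\fl'$ denote primes of $\F_Q[T]$ of degree $e$, different from $\p$. Let $f$ be the trace function of $\cF$ on $k_Q$, and put
\[T_\fl f(\phi)=\sum_Hf\big(j(\phi/H)\big),\]
where $H$ runs over the $k_Q$-rational lines in $\phi[\fl]$. If $j(\phi)\neq0$, this depends only on $j(\phi)$.

For $\fn$ prime to $\p$, the modular curve $X_0(\fn)$ over $k_Q$ is smooth and geometrically connected. Its genus is at most its degree over the $j$-line \cite{Dri74,Gek86}. Let $u_1,u_2\colon X_0(\fn)\to\PP^1$ give the $j$-invariants of the source and the target of the isogeny. For $\fn=\fl\fl'$ with $\fl\neq\fl'$, these maps have degree $\nu=(Q^e+1)^2$ and are \'etale over $\Gm$.

\begin{lemma}\label{disjoint}
For large $Q$ and all but $O(Q^2)$ pairs $\fl\neq\fl'$, the sheaves $u_1^*\cF$ and $u_2^*\cF$ on $X_0(\fl\fl')$ have no common geometric constituent.
\end{lemma}

\begin{proof}
Put $\fn=\fl\fl'$. Let $\mathcal H$ be a common constituent. Pure lisse sheaves are geometrically semisimple \cite{Del80}, so $\mathcal H\subseteq u_1^*\cF'$ for some geometric constituent $\cF'$ of $\cF$. Let $\Pi=\pi_1(U_{\bar k})$, and let $\Pi'$ be the subgroup of index $\nu$ defined by $u_1$.

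Suppose that a subgroup $W\subseteq\Pi$ acts non-trivially on $\cF'$. Choose $\omega_1,\dots,\omega_r\in\Pi$ with $\sum\omega_i\mathcal H=\cF'$. For every $\omega\in\Pi$, some $\omega\omega_i\mathcal H$ is not fixed pointwise by $W$. Integrating over $\omega$, we find that
\begin{equation}\label{prop}
\omega\mathcal H\not\subseteq(\cF')^W\quad\text{for at least $\nu/r$ of the sheets }\omega\Pi'.
\end{equation}

We first show that $\cF'$ is tame at $\infty$. Over $\bar k((1/j))$, Tate uniformization \cite[Chapter 6]{Pap23} presents the universal module as the Carlitz module $\psi$ modulo a lattice. The generator $\lambda$ of this lattice has valuation $-1/(Q-1)$. The $\fn$-torsion is generated by a root of $\psi_\fn(x)=\lambda$. Here $\psi_\fn$ is a separable additive polynomial with constant coefficients, so the only positive upper ramification break is $1/(Q-1)$. The $Q^{2e}$ roots $x$ give quotients whose $j$-invariant has valuation $-Q^{-2e}$. They define one cusp, at which $u_1$ has ramification index $Q^{2e}$ and $u_2$ has a simple pole.

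Suppose that $\cF'$ has a slope $\sigma>0$ at $\infty$, and let $W$ be the upper ramification group of index $\sigma$. For large $Q$, the group $W$ fixes all sheets, and fewer than $\nu/r$ sheets belong to other cusps. By \eqref{prop} and Herbrand's theorem, $\mathcal H$ has a slope at least $Q^{2e}(\sigma-1/(Q-1))$ at our cusp. But the slopes of $u_2^*\cF$ there are those of $\cF$. This is a contradiction for large $Q$.

The pullback of $\cF'$ by $j=g^{Q+1}$ is thus non-constant and tame at infinity. It must ramify above some $x_0$ in $\Sigma=(\Aff^1\smallsetminus U)(\bar k)$. Let $W$ be the corresponding inertia group. It fixes all sheets, because the $\fn$-torsion of $\theta+g\tau+\tau^2$ is \'etale over the $g$-line. The sheets correspond to the cyclic submodules $H$ of order $\fn$ in the module $\phi_0$ with invariant $x_0$. By \eqref{prop}, $\mathcal H$ is ramified at $(\phi_0,H)$ for at least $\nu/r$ of them, and then $j(\phi_0/H)\in\Sigma$. So there is a module $\phi_1$ with invariant in $\Sigma$ such that
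\begin{equation}\label{many}
\#\{H:\phi_0/H\cong\phi_1\}\gg Q^{2e}.
\end{equation}

If $\phi_0$ is supersingular, the left side is an entry of a Brandt matrix. The supersingular points have weights $1$ or $1/(Q+1)$. Their total mass is $(Q^{\deg\p}-1)/(Q^2-1)$ \cite{Gek91}, which is at least $Q$ because $\deg\p\geq3$. By the Jacquet--Langlands correspondence and Drinfeld's theorem \cite{Dri88}, the eigenvalues of this matrix orthogonal to the constants are at most $4Q^e$ in absolute value. The entry is therefore $O(Q^{2e-1}+Q^{e+1/2})$, contradicting \eqref{many}.

If $\phi_0$ is ordinary, then $\operatorname{Hom}(\phi_0,\phi_1)$ has rank at most $2$ over $\F_Q[T]$. Multiplication by $T$ raises the $\tau$-degree by $2$. So the elements of $\tau$-degree at most $2e$ form a space of dimension at most $2e+2$ over $\F_Q$. Hence \eqref{many} holds for only $O(Q^2)$ ideals $\fn$.
\end{proof}

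\begin{proposition}\label{meansq}
As $Q\to\infty$, the mean of $|S_Q(a,\mu)|^2$ over $\cA(\F_Q)$ is $O(Q^{2\gamma-e})$.
\end{proposition}

\begin{proof}
Put $F=\sum_\fl T_\fl f$. For $\phi$ in a fundamental class $\cI$, the rational lines in $\phi[\fl]$ are the kernels of the $1+(D/\fl)$ ideals of norm $\fl$. Each such ideal permutes $\cI$. Hence
\[\sum_{\phi\in\cI}F(\phi)=S_Q(a,\mu)\sum_\fl\Big(1+\Big(\frac D\fl\Big)\Big).\]
By Weil's bound, the last sum is $\gg Q^e$. Apply Cauchy--Schwarz and \eqref{size}, and sum over all classes. This gives
\begin{equation}\label{cs}
Q^{2e}\sum_{(a,\mu)}|S_Q(a,\mu)|^2\ll Q^{\gamma}\Big(Q\sum_{j\in k_Q^\times}|F(j)|^2+Q^{2e+2}\Big),
\end{equation}
where the last term accounts for $j=0$.

Expand the square, and consider $\sum_jT_\fl f(j)\overline{T_{\fl'}f(j)}$. It is a sum over triples $(\phi,H,H')$. These are points of $X_0(\fl\fl')$, or of $X_0(\fl)$ when $H=H'$. So the sum is always $O(Q^d)$. For $\fl\neq\fl'$, pass to the cyclic isogeny $\phi/H\to\phi\to\phi/H'$. Up to $O(\nu)$, the sum becomes that of $f(u_1x)\overline{f(u_2x)}$ over $x\in X_0(\fl\fl')(k_Q)$. The genus, the number of singular points and the total Swan conductor involved are all $O(\nu)$. For the pairs in Lemma \ref{disjoint}, Deligne's bound \cite{Del80} therefore gives $O(Q^{d/2+2e})$.

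There are $O(Q^e)$ other pairs, including the diagonal ones. Hence
\[\sum_{j\in k_Q^\times}|F(j)|^2\ll Q^{d+e}+Q^{d/2+4e}\ll Q^{d+e}.\]
Insert this in \eqref{cs} and use $\#\cA(\F_Q)\gg Q^{d+1-\gamma}$.
\end{proof}

\subsection{The case of an individual class}

\begin{proof}[Proof of Theorem A$'$]
By \cite{Del80}, the sheaf $R^i\ch_!\cP$ is mixed of integer weights at most $i$. So a weight $w\geq w_0$ occurs only in degrees where this sheaf is lisse, by Theorem \ref{lisse}. For such $w$, let $t_w$ be the alternating sum, over $i$, of the trace functions of the irreducible constituents of weight $w$. We show by descending induction on $w$ that $t_w$ vanishes on $\cA(\F_{q^n})$ for every $n\equiv1\pmod{n_1}$.

Assume this for all higher weights. Then the trace \eqref{trace} equals $t_w+O(Q^{(w-1)/2})$. By Proposition \ref{meansq}, its mean square is $O(Q^{2(\gamma+d-1)-e})$, which is $o(Q^w)$. So the mean square of $Q^{-w/2}t_w$ on $\cA(\F_Q)$ tends to $0$.

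Normalize the constituents of weight $w$ to have weight $0$. Let $\mathbf K$ be a maximal compact subgroup of the arithmetic monodromy group of their direct sum, and let $\mathbf K_0$ be its geometric part. The function $Q^{-w/2}t_w$ is obtained by evaluating a virtual character $\varphi$ of $\mathbf K$ at Frobenius classes. Over $\F_{q^n}$, these classes lie in a coset $\omega^n\mathbf K_0$, with $\omega$ fixed. Deligne's equidistribution theorem \cite[\S3.5]{Del80} shows that the mean square is
\[\int_{\omega^n\mathbf K_0}|\varphi|^2+O(q^{-n/2}).\]
Fix $n'\equiv1\pmod{n_1}$. By compactness, $\omega^n\to\omega^{n'}$ along some sequence $n\to\infty$ with $n\equiv1\pmod{n_1}$. Hence the integral of $|\varphi|^2$ over $\omega^{n'}\mathbf K_0$ is zero. By continuity, $\varphi$ vanishes on this coset, which completes the induction.

Now take $n=1$ and any $(a,\mu)\in\cA(\F_q)$. The eigenvalues of weight at least $w_0$ contribute nothing to \eqref{trace}. The others have absolute value at most $q^{w_0/2}$, and Lemma \ref{betti} bounds their number. Since $\eps d>3$, we conclude that
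\[|S_q(a,\mu)|\leq(\cond d)^{C_0d}\,q^{w_0/2-(d-1)}\leq(\cond d)^{C_0d}\,q^{\gamma-\eps d/3}.\qedhere\]
\end{proof}

\end{document}
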